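# The growth of k-systems of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed orientable surface of genus g ≥ 2 carries at most (k+1)(12g)^{k+1} pairwise non-homotopic simple closed curves that pairwise intersect at most k times. This proves Greene's conjecture for every k ≥ 1. We also determine the order of the maximum for every genus and number of punctures, and its exact asymptotics when the punctures dominate. Both answers depend on the parity of k. Finally, on a fixed surface of genus g with n punctures, we show that the maximum has order k^{3g−3+n}.

## 1. Introduction

Let $S=S_{g,n}$ be the connected orientable surface of genus $g$ with $n$ punctures, with $\chi=2-2g-n<0$. A *curve* is a simple closed curve that is not null-homotopic. It is *essential* if it is not homotopic into a puncture. A *$k$-system* is a set of pairwise non-homotopic curves, any two of which have geometric intersection number $i(\alpha,\beta)\le k$. Let $N_k(S)$ be the largest size of a $k$-system of essential curves. Juvan, Malnič and Mohar [JMM] proved that it is finite and raised the problem of estimating it.

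### Previous results

*Growing genus.* Przytycki [Pr] showed that the analogous maximum for arcs has order $|\chi|^{k+1}$, and deduced $N_k(S)=O_k(|\chi|^{k^2+k+1})$. Aougab, Biringer and Gaster [ABG] improved this to $O_k(|\chi|^{3k}/\log^2|\chi|)$. Greene [Gr] proved
$$c_k\,g^{k+1}\le N_k(S_{g,0})\le C_k\,g^{k+1}\log g$$
and conjectured that the lower bound gives the true order. Aougab and Gaster [AG2] recently proved the case $k=1$, with the bound $2016|\chi|^2+338|\chi|$. They expect their hyperbolic-geometric method to extend to larger $k$. I know of no earlier proof for any $k\ge2$.

*Growing number of punctures.* For fixed $g$, the order is $n$ when $k=1$ [MRT] and $n^3$ when $k=2$ [ABG]. Greene observed that the parity of $k$ seems to matter, and asked for the size of the largest 3-system in genus one.

*Growing $k$.* On the torus the maximum is asymptotic to $k$, by an argument of Agol (see [AG1]). For a general fixed surface, [HMP] gives the bound $e^{O(\sqrt k)}$, even for non-simple curves. The growth exponent for simple curves does not seem to have been determined when $3g-3+n\ge2$.

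### New results

**Theorem 1.** *For all $k\ge1$ and all $S$,*
$$N_k(S)\le (k+1)\,(6|\chi|+8)^{k+1}.$$
*The bound also holds if curves around punctures are allowed. In particular $N_k(S_{g,0})=\Theta_k(g^{k+1})$, as Greene conjectured.*

For $k=1$ this lowers the leading constant from 2016 to 72.

**Theorem 2.** *Let $k\ge1$ and $S_{g,n}\ne S_{0,3}$. With constants depending only on $k$,*
$$N_k(S_{g,n})=\begin{cases}\Theta\big(|\chi|^{k+1}\big)&k\text{ even},\\ \Theta\big((g+1)|\chi|^{k}\big)&k\text{ odd}.\end{cases}$$
*Moreover,*
$$N_k(S_{g,n})=\begin{cases}\dbinom n{k+1}+O_k\big((g+1)|\chi|^k\big)&k\text{ even},\\[3mm] (2g+1)\dbinom nk+O_k\big((g+1)^2|\chi|^{k-1}\big)&k\text{ odd}.\end{cases}$$

These are asymptotic formulas whenever $n\to\infty$ and $g=o(n)$. For example, $N_3(S_{1,n})=n^3/2+O(n^2)$, which answers Greene's question asymptotically.

**Theorem 3.** *For fixed $S=S_{g,n}\neq S_{0,3}$, we have $N_k(S)=\Theta_S(k^{3g-3+n})$ as $k\to\infty$.*

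### Methods and credit

To prove Theorem 1, we write curves as cyclic words in a trivalent graph. Linear algebra bounds the number of curves in terms of the number of paths that extend in all four possible ways at their two ends. These are the strong bispecial factors of combinatorics on words [Ca]. We count them by showing that each branching uses up one crossing. That step, Lemma 2.2, is a combinatorial form of Przytycki's slit argument which can be applied at both ends of a word. Crossings are counted by linked pairs, as in [CL].

Theorem 2 uses induction on the punctures, as do [MRT] and [ABG]. The new ingredient is a Sauer–Shelah type recurrence in which a puncture is either forgotten or replaced by a crosscap. Theorem 3 combines the Thurston symplectic form with a lattice point count.

We use the following standard facts, which also hold on non-orientable surfaces [Ep, HS].

- Homotopic curves are isotopic, and so are homotopic essential simple arcs.
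- Two transverse curves realize their intersection number unless some complementary region is an unpunctured bigon.
- A homeomorphism of the Möbius band fixing the boundary pointwise is isotopic to the identity relative to the boundary.

## 2. Proof of Theorem 1

Let $\Gamma$ be a finite $k$-system. If $S$ is closed, realize $\Gamma$ by geodesics and remove a point lying on none of them. We may therefore assume that $S$ is a thickening of a trivalent ribbon graph $G$. The number $D$ of directed edges of $G$ is at most $6|\chi|+6$, where $\chi$ refers to the original surface. We will prove
$$|\Gamma|\le(k+1)\,D\,(D+2)^k.\tag{1}$$

### 2.1 Words and crossings

A *path* is a non-backtracking edge path $w=e_1\cdots e_m$ in $G$, of length $|w|=m\ge1$. Each directed edge has two possible predecessors and two possible successors. In each pair, number the left one $-1$ and the right one $+1$, as seen when travelling along the edge.

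A *word* is a triple $u=(a,w,b)$, where $w$ is a path and $a,b\in[-1,1]$ are real numbers, the *entry* and *exit labels*. A label in $(-1,1)$ may be pictured as stopping between the two branches. The reverse of $u$ is $\bar u=(-b,\bar w,-a)$.

Each interval $i\le j$ of positions gives a *subword* with path $e_i\cdots e_j$. Its entry label is $a$ if $i=1$, and otherwise is the number of $e_{i-1}$ as a predecessor of $e_i$. Its exit label is defined likewise. Subwords at different positions are counted separately.

Two words $(a,z,b)$ and $(a',z,b')$ with the same path are *linked* if
$$(a-a')(b-b')<0.$$
Let $\operatorname{cr}(u,v)$ be the number of linked pairs $(p,q)$ in which $p$ is a subword of $u$ and $q$ is a subword of $v$ or of $\bar v$. This number is symmetric and invariant under reversal. It does not increase on passing to subwords.

A *$k$-family* is a finite set $U$ of words such that $\operatorname{cr}(u,u)=0$ and $\operatorname{cr}(u,v)\le k$ for all $u,v\in U$.

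An oriented curve $\alpha$ is represented by a unique cyclic non-backtracking path, of length $|\alpha|$ say. This cyclic path is not a proper power. Subpaths and subwords of $\alpha$ are taken in its bi-infinite periodic extension, so their labels are $\pm1$.

**Lemma 2.1.** *If $u,v$ are subwords of curves $\alpha,\beta$ with $|u|\le|\alpha|$ and $|v|\le|\beta|$, then $\operatorname{cr}(u,v)\le i(\alpha,\beta)$.*

*Proof.* The universal cover of $G$ is a planar tree, in which lifts of curves are lines. A linked pair $(p,q)$ determines, up to deck transformations, a lift of $\alpha$ and a lift of $\beta$. These lines overlap exactly in a lift of the common path, and their ends alternate.

Conversely, the two lines determine the length and relative direction of the overlap, and its positions modulo $|\alpha|$ and $|\beta|$. By the length hypothesis, they determine $(p,q)$. Finally, each orbit of pairs of lifts with alternating ends forces its own intersection point on any transverse representatives of $\alpha$ and $\beta$. ∎

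### 2.2 Each branching uses up a crossing

A *half-word* is a pair $s=(a,w)$, and we write $s[x]=(a,w,x)$. For a set of words $U$, a directed edge $e$ and a number $b\in(-1,1)$, put
$$\partial_{e,b}U=\{\,s[b]: s\text{ ends with }e,\text{ and } s[x],s[y]\in U\text{ for some }x<b<y\,\}.$$

**Lemma 2.2.** *Let $U$ be a $k$-family. If $k\ge1$, then $\partial_{e,b}U$ is a $(k-1)$-family. If $k=0$ and all words in $U$ have entry label $0$, then $|\partial_{e,b}U|\le1$.*

*Proof.* We call the exit label of a whole word its *final label*.

**Step 1: self-crossings.** Let $s[b]\in\partial_{e,b}U$, and suppose that $(p,q)$ is a linked pair of $s[b]$ with itself. We claim that the final label supplies at most one of the four labels of $p$ and $q$.

It cannot supply both exit labels, since these differ. The only other possibility is that it supplies the exit of $p$ and, after reversal, the entry of $q$. In that case the common path $z$ and its reverse are both terminal segments of $s$. Then $z=\bar z$, which is impossible for a non-backtracking path.

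So the final label occurs in at most one of the two strict inequalities that express linking. Moving it in the appropriate direction, to $x$ or to $y$, preserves that inequality. This produces a self-crossing of a word in $U$, a contradiction. Hence $\operatorname{cr}(s[b],s[b])=0$.

**Step 2: an order.** To a half-word ending with $e$, associate the sequence of entry labels of its suffixes of lengths $1,2,\dots$. Write $s\prec t$ if the two sequences differ at some common index and that of $s$ is smaller at the first such index. This relation is transitive. Equivalently, $s\prec t$ if $s$ and $t$ have suffixes with the same path, and the suffix of $s$ has the smaller entry label. If $s$ and $t$ are incomparable, then one is a suffix of the other, including its label.

Let $s[b],t[b]\in\partial_{e,b}U$. If $s$ and $t$ are incomparable, then $\operatorname{cr}(s[b],t[b])=0$ by Step 1. If in addition both have entry label $0$, then $s=t$, since proper suffixes have entry label $\pm1$. It therefore suffices to prove
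$$s\prec t\quad\Longrightarrow\quad\operatorname{cr}(s[b],t[b])+1\le k.$$

**Step 3: the extra crossing.** Assume $s\prec t$. Consider a linked pair $(p,q)$ of $s[b]$ and $t[b]$ in which $p$ is a suffix of $s[b]$. Let $c\ne b$ be the exit label of $q$. We claim that $c<b$.

Suppose $c>b$. Then $q$ has a smaller entry label than $p$. The half-word $q^\circ$ underlying $q$ thus satisfies $q^\circ\prec s\prec t$. So some suffix of $q$ has the same path as a suffix of $t[b]$, with a smaller entry label and a larger exit label. This is a self-crossing of $t[b]$, contrary to Step 1.

Thus, in linked pairs, the final label of $s[b]$ is only ever compared with smaller labels. By the symmetric argument, the final label of $t[b]$ is only ever compared with larger labels, when the pair is read in the direction of $t$.

Choose $x<b<y$ with $s[y],t[x]\in U$. Raising the final label of $s[b]$ to $y$ and lowering that of $t[b]$ to $x$ preserves every linked pair. It also creates a new one, formed by the suffixes that witness $s\prec t$. Hence
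$$\operatorname{cr}(s[b],t[b])+1\le\operatorname{cr}(s[y],t[x])\le k.\qquad∎$$

**Lemma 2.3.** *Let $j\ge0$. Let $U$ be a $j$-family whose words all have the same first edge, entry label $0$, the same last edge $e$, and the same exit label $b\in(-1,1)$. Then $|U|\le(D+2)^{j+1}$.*

*Proof.* Encode each word by the exit labels of its successive prefixes. The code has the form $(\pm1,\dots,\pm1,b)$, so no code is an initial segment of another. The codes are therefore the leaves of their prefix tree.

Let $U'$ be the $j$-family of all prefixes of words in $U$. The internal nodes of the tree are half-words $s$, and the children of $s$ correspond to the labels $x$ with $s[x]\in U'$. These labels lie in $\{-1,b,1\}$ if $s$ ends with $e$, and in $\{-1,1\}$ otherwise.

Choose $-1<b_1<b<b_2<1$. The number of leaves of a rooted tree is one plus the sum, over internal nodes, of the number of children minus one. Therefore
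$$|U|\le1+|\partial_{e,b_1}U'|+|\partial_{e,b_2}U'|+\sum_{e'\ne e}|\partial_{e',0}U'|.$$
By Lemma 2.2 and induction on $j$, each of these $D+1$ sets has at most $(D+2)^j$ elements. ∎

Call a path $w$ *full* in $U$ if all four words $(\pm1,w,\pm1)$ belong to $U$.

**Proposition 2.4.** *For $k\ge1$, a $k$-family has at most $D^2(D+2)^{k-1}$ full paths.*

*Proof.* Consider the full paths $w$ with a given first edge and a given last edge. Lemma 2.2, applied to the reversed words, shows that the words $(0,w,\pm1)$ form a $(k-1)$-family. Now apply the lemma at the other end. If $k=1$, there is at most one such $w$. If $k\ge2$, the words $(0,w,0)$ form a $(k-2)$-family, and Lemma 2.3 applies. ∎

### 2.3 From full paths to curves

Let $\Gamma^\pm$ consist of the curves of $\Gamma$ with both orientations, so that $|\Gamma^\pm|=2|\Gamma|$. Put
$$L=\{\,u: u\text{ is a subword of some }\gamma\in\Gamma^\pm\text{ with }|u|\le|\gamma|\,\}.$$
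By Lemma 2.1, $L$ is a $k$-family. Let $B$ be its number of full paths.

Call $\alpha\in\Gamma^\pm$ *wrapped* if it shares a subpath of length $|\alpha|+1$ with some other $\beta\in\Gamma^\pm$ satisfying $|\beta|\ge|\alpha|$.

**Lemma 2.5.** *At most $2D+B$ members of $\Gamma^\pm$ are not wrapped.*

*Proof.* Let $\Omega$ be the set of these members. Suppose that each of the four words $(\pm1,w,\pm1)$ occurs in some member of $\Omega$. We first show that $w$ is full in $L$.

If not, one of the four occurs in some $\alpha\in\Omega$ with $|w|>|\alpha|$. A different one of the four occurs in some $\beta\in\Omega$. Since $w$ contains a whole period of $\alpha$, it has only one extension in $\alpha$, so $\beta\ne\alpha$. Then the shorter of $\alpha,\beta$ is wrapped, a contradiction.

For $c\in\mathbb Q^\Omega$ and a path $w$, put
$$\mu_c(w)=\sum_{\gamma\in\Omega}c_\gamma\cdot\#\{\text{positions modulo }|\gamma|\text{ at which }w\text{ starts in }\gamma\}.$$
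Impose $2D+B$ linear conditions on $c$. First, $\mu_c$ must vanish on the $2D$ paths of length two. Second, for each full path $w$, it must vanish on one chosen extension $ewe'$.

We claim that $\mu_c$ then vanishes on all paths of length at least two, by induction on length. For any path $w$, the $2\times2$ matrix $(\mu_c(ewe'))_{e,e'}$ has row sums $\mu_c(ew)$ and column sums $\mu_c(we')$. These vanish by induction. The matrix also has a zero entry, because either some extension does not occur in $\Omega$ or $w$ is full. So the whole matrix is zero.

A sufficiently long subpath of $\gamma\in\Omega$ occurs in no other member of $\Omega$. Hence $c=0$, and $|\Omega|\le2D+B$. ∎

To count wrapped curves, we need one more observation.

**Lemma 2.6.** *Let $\beta=e_1\cdots e_m$ be a curve. For $1\le t<m$ with $e_{t+1}=e_1$, let $\alpha_t$ be the closed path $e_1\cdots e_t$. Then $i(\alpha_t,\beta)\le k$ for at most $2k$ such values of $t$.*

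*Proof.* Draw $\beta$ as an embedded curve that follows its cyclic path through the bands of the ribbon graph. Let $I$ be the transverse arc across the band of $e_1$. Let $x_0,x_t\in I$ be the points where $\beta$ traverses $e_1$ and $e_{t+1}$. Suppose that exactly $d-1$ points of $\beta\cap I$ lie strictly between them. It suffices to show that $i(\alpha_t,\beta)\ge d$, since at most $k$ points on each side of $x_0$ have $d\le k$.

Represent $\alpha_t$ by following $\beta$ from $x_0$ to $x_t$ and returning along $I$. The curve $\beta$ crosses $I$ in the same direction at both points. So the returning segment leaves $\beta$ on one side and arrives from the other.

A bi-infinite lift of this loop therefore passes from one side to the other of $d$ lifts of $\beta$ per period. Consecutive lifts in this sequence are distinct, because a lift of $I$ meets each lift of $\beta$ at most once. The loop thus traces a non-backtracking line in the tree dual to the lifts of $\beta$, and $\alpha_t$ has translation length $d$ on that tree. Hence every loop homotopic to $\alpha_t$ crosses $\beta$ at least $d$ times. ∎

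**Lemma 2.7.** *At most $(2k+1)(D+B)$ members of $\Gamma^\pm$ are wrapped.*

*Proof.* Let $\alpha$ be wrapped, with $\beta$ as in the definition. Extend their common subpath backwards until they disagree. This must happen, as they are distinct periodic paths. The extended subpath begins with a path $P_\alpha=w_\alpha f$, where $w_\alpha$ is one period of $\alpha$ and $f$ is the first edge of $w_\alpha$. The path $P_\alpha$ determines $\alpha$.

The curves $\alpha$ and $\beta$ enter $P_\alpha$ by different edges, and both have length at least $|w_\alpha|$. This gives the following property.

> (∗) If $w$ is a nonempty proper prefix of $P_\alpha$, followed in $P_\alpha$ by the successor numbered $x$, then both $(-1,w,x)$ and $(1,w,x)$ lie in $L$.

Fix $f$ and form the prefix tree of the paths $P_\alpha$ that begin with $f$. Each node has at most two children. By (∗), a node with two children is a full path. So the tree has at most $1+B_f$ leaves, where $B_f$ is the number of full paths beginning with $f$.

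Every $P_\alpha$ in the tree is a prefix of some leaf $P_\gamma$. By Lemma 2.6 applied to $\gamma$, each leaf has at most $2k$ proper prefixes of the form $P_\alpha$. So at most $(2k+1)(1+B_f)$ of the paths $P_\alpha$ begin with $f$. Now sum over $f$. ∎

Lemmas 2.5 and 2.7 and Proposition 2.4 give
$$2|\Gamma|\le(2k+2)B+(2k+3)D\le(2k+2)(B+2D)\le(2k+2)\,D\,(D+2)^k.$$
This is (1). With Greene's lower bound, which also follows from §4.2, Theorem 1 is proved. ∎

## 3. Forgetting a puncture or blowing it up

In this section $\Sigma$ is a closed connected surface, possibly non-orientable. Let $P\subset\Sigma$ be finite with $|P|\ge4$, let $p\in P$, and put $P'=P\setminus\{p\}$. Curves around punctures are allowed. Note that $i(\gamma,\gamma)\le1$ for every curve $\gamma$.

The *blow-up* $\Sigma^p$ is obtained by replacing a small disc about $p$ with a Möbius band, whose core we call $E$. With coefficients in $\mathbb Z/2$, there is an orthogonal splitting $H_1(\Sigma^p)=H_1(\Sigma)\oplus\langle E\rangle$, and $E\cdot E=1$.

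**Proposition 3.1.** *Let $k\ge1$ and let $\Gamma$ be a finite $k$-system on $\Sigma\setminus P$. Let $\Gamma^-$ be the $k$-system of nontrivial homotopy classes that its members represent on $\Sigma\setminus P'$. Then there is a $(k-1)$-system $\Gamma^+$ on $\Sigma^p\setminus P'$ such that*
$$|\Gamma|\le|\Gamma^-|+|\Gamma^+|+\varepsilon,$$
*where $\varepsilon=1$ if $\Gamma$ contains the curve around $p$, and $\varepsilon=0$ otherwise. Each member of $\Gamma^+$ crosses $E$ exactly once and has mod 2 class $[\gamma]+E$ for some $\gamma\in\Gamma$.*

A *loop at $p$* is a curve on $\Sigma\setminus P'$ that passes through $p$. A loop $\ell$ at $p$ has two *push-offs* $\ell^\pm$ on $\Sigma\setminus P$, obtained by a small detour on either side of $p$. Call two distinct isotopy classes of curves on $\Sigma\setminus P$ *adjacent* if they are the push-offs of one loop.

A generic isotopy crosses $p$ finitely many times. So the classes lying over a given curve of $\Sigma\setminus P'$ form a connected graph. (Compare the trees of [KLS]. We need only connectedness.)

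**Lemma 3.2.** *Let $x\ne z$ both be adjacent to $y$, and let $\delta$ be a curve on $\Sigma\setminus P$. If $i(x,\delta)<i(y,\delta)$, then $i(y,\delta)<i(z,\delta)$.*

*Proof.* Put $y$ and $\delta$ in minimal position. By hypothesis they intersect. Any neighbour $w$ of $y$ is obtained by pushing a thin finger of $y$ across $p$, along an embedded arc $\phi$ from $y$ to $p$ whose interior misses $y\cup P$. For the given class $w$, choose $\phi$ to minimize $r=|\phi\cap\delta|$. The resulting representative of $w$ meets $\delta$ in $i(y,\delta)+2r$ points.

We claim that if $r>0$, then $w$ and $\delta$ have no unpunctured bigon. The complementary regions meeting the inside of the finger are rectangles, the tip containing $p$, and a region at the base with at least two sides on $w$. None of these is an unpunctured bigon. For a bigon outside the finger, there are four possibilities for its side on $w$.

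1. The side lies in $y$. This contradicts the minimal position of $y$ and $\delta$.
2. It runs along $\phi$ between two consecutive crossings. Moving $\phi$ across the bigon reduces $r$.
3. It runs along $y$ and then along $\phi$ to the first crossing. Sliding the foot of $\phi$ along $y$ reduces $r$.
4. It runs around the tip. Then the bigon and the tip together form a disc bounded by $\delta$ whose only puncture is $p$. This contradicts $i(y,\delta)>0$.

This proves the claim. So $r>0$ implies $i(w,\delta)>i(y,\delta)$.

The arc for $x$ therefore has $r=0$, and it lies in the region $R$ of $\Sigma\setminus(y\cup\delta)$ that contains $p$. Passing from $y$ to $x$ just moves $p$ across a side of $R$. Since the intersection number drops, $R$ must be a bigon whose only puncture is $p$.

All arcs in $R$ from $y$ to $p$ are isotopic, so they all give the neighbour $x$. The arc for $z$ must then have $r>0$, and $i(z,\delta)>i(y,\delta)$. ∎

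Give $\Sigma\setminus P$ a complete hyperbolic metric of finite area. Loops at $p$ are represented by simple geodesics with both ends in the cusp $p$.

**Lemma 3.3.** *Let $\ell_1\ne\ell_2$ be geodesic loops at $p$ with $X$ crossings away from $p$. Put $c=1$ if their ends alternate around $p$, and $c=2$ otherwise. Then some push-off of $\ell_1$ and some push-off of $\ell_2$ have intersection number $X+c$.*

*Proof.* Truncate $\ell_2$ at a small horocycle, and close it up by a horocyclic arc that meets $\ell_1$ exactly $c$ times. This gives a push-off $\delta$ meeting $\ell_1$ in $X+c$ points.

Suppose $\ell_1$ and $\delta$ have a bigon in $\Sigma\setminus P$, and lift it to the hyperbolic plane. Since $c\ge1$, its side on $\delta$ lies within one truncated lift $\tilde\ell_2$ and the two adjoining horocyclic arcs. Its other side lies on a lift $\tilde\ell_1$. Each corner is either a crossing of $\tilde\ell_1$ and $\tilde\ell_2$, or lies on a horocycle centred at a common ideal endpoint. The two geodesics thus share two points of the compactified plane, which is impossible.

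Now form $\ell_1^\pm$ inside a much smaller horodisc. Both meet $\delta$ in $X+c$ points. Let $\sigma$ be the component through $p$ of the loop $\ell_1$ cut along $\delta$. By the previous paragraph, an unpunctured bigon of $\ell_1^\pm$ and $\delta$ must have the pushed copy of $\sigma$ as a side. It must lie on the side away from $p$.

If both push-offs had such a bigon, the two bigons would lie on opposite sides of $\sigma$. Their other sides would make up all of $\delta$. Then $\delta$ would be null-homotopic in $\Sigma\setminus P'$, which it is not. So one of $\ell_1^\pm$ is in minimal position with $\delta$. ∎

*Proof of Proposition 3.1.* The curve around $p$ is the only one that becomes null-homotopic when $p$ is forgotten. Discard it. Join each pair of remaining members that lie over the same class of $\Gamma^-$ by a shortest path in the adjacency graph. Let $H$ be the graph formed by the remaining members and these paths. It has $|\Gamma^-|$ components, and hence at least $|\Gamma|-\varepsilon-|\Gamma^-|$ edges.

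By Lemma 3.2, for every curve $\delta$, the maximum of $i(\cdot,\delta)$ on each chosen path is attained at an endpoint. Apply this first with $\delta\in\Gamma$, and then with $\delta$ a vertex of $H$. We obtain $i(x,y)\le k$ for all vertices $x,y$ of $H$.

Choose a geodesic loop at $p$ for each edge of $H$. These loops are distinct, since their pairs of push-offs differ. By Lemma 3.3, any two of them satisfy $X+c\le k$.

Replace a small horodisc at $p$ by the Möbius band $\mathbb{RP}^2\setminus\Delta$, where $\Delta$ is an open round disc in the affine plane. Take $E$ to be the line at infinity. Close each truncated loop by the part outside $\Delta$ of the projective line through its two endpoints. Let $\Gamma^+$ be the resulting set of curves. Each crosses $E$ once and has the stated homology class.

Two projective lines meet once. Here they meet inside $\Delta$ exactly when their endpoints on $\partial\Delta$ alternate. So two members of $\Gamma^+$ cross $X+c-1\le k-1$ times.

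Finally, the members of $\Gamma^+$ are pairwise non-homotopic. A lift of one of them to the universal cover crosses a sequence of lifts of $E$. Consecutive terms are distinct, because the loop is an essential arc. The sequence is therefore the axis of the curve in the tree dual to the lifts of $E$, and it depends only on the homotopy class of the curve. Two consecutive terms determine the homotopy class of the arc between them, and hence the original geodesic loop. ∎

## 4. Proof of Theorem 2

### 4.1 Upper bounds

For $n<3$, the upper bounds follow from Theorem 1. Assume $n\ge3$.

For $0\le j\le k$, let $\Sigma_j$ be the closed orientable surface of genus $g$ blown up at $j$ points, with cores $E_1,\dots,E_j$. Puncture it at $n$ points off the cores. Let $F_j(n)$ be the supremum of the sizes of finite $(k-j)$-systems on this surface such that:

- (a) every member has mod 2 class $v+E_1+\dots+E_j$ for some $v\in H_1(\Sigma_0;\mathbb Z/2)$;
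- (b) if $j\ge1$, every member has a representative crossing $E_j$ exactly once.

For $j\ge1$, condition (a) excludes curves around punctures. Proposition 3.1 therefore gives
$$F_j(n)\le F_j(n-1)+F_{j+1}(n-1)+\mathbf 1_{j=0}\qquad(j<k,\ n\ge4).\tag{2}$$

**The case $n=3$.** We claim that
$$F_j(3)=O_k\big((g+1)^{k+1-j}\big)\qquad(0\le j<k).\tag{3}$$
For $j=0$ this is Theorem 1.

For $j\ge1$, take geodesic representatives, discard $E_j$ if it is a member, and cut along $E_j$. We obtain essential simple arcs that pairwise cross at most $k-j$ times. These arcs are pairwise non-homotopic. Indeed, two curves giving homotopic arcs can be isotoped to agree outside a Möbius neighbourhood of $E_j$. Inside it they are non-separating arcs with the same endpoints. They thus differ by a homeomorphism of the band fixing its boundary, and so they are isotopic.

If the cut surface is non-orientable, choose one lift of each arc to its orientation double cover. Przytycki's theorem [Pr, Theorem 1.5] states that an orientable punctured surface of Euler characteristic $\chi'<0$ carries $O_m(|\chi'|^{m+1})$ pairwise non-homotopic essential simple arcs that pairwise cross at most $m$ times. Taking $m=k-j$ proves (3).

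**The case $j=k$.** Here the members are disjoint. Let $m$ be their number.

If $k$ is odd, then $0=v\cdot v'+k$ modulo 2, so $v\cdot v'=1$ for any two members. The Gram matrix of their classes $v$ is the all-ones matrix minus the identity, which has rank at least $m-1$. Hence, as in [MRT],
$$F_k(n)\le2g+1\qquad(k\text{ odd}).\tag{4}$$

If $k$ is even, then (a) shows that the members are two-sided and non-separating. Cutting along them leaves pieces of negative Euler characteristic. A piece $Q$ has at most $2-\chi(Q)\le3|\chi(Q)|$ boundary components and punctures in total. Summing over the pieces gives $2m+n\le3(2g+k+n-2)$, so
$$F_k(n)\le(n-3)+3g+\tfrac32k\qquad(k\text{ even}).\tag{5}$$

**Solving the recurrence.** Put $r=n-3$. By Pascal's rule, (2), (4) and (5) give
$$F_0(n)\le r+\sum_{j<k}\binom rjF_j(3)+\begin{cases}\binom r{k+1}+(3g+\frac32k)\binom rk&k\text{ even},\\[1mm](2g+1)\binom rk&k\text{ odd}.\end{cases}$$
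The $n$ curves around the punctures can be added to any system of essential curves, so $N_k(S_{g,n})\le F_0(n)-n$. By (3), the sum over $j$ is $O_k((g+1)^2|\chi|^{k-1})$. This proves all the upper bounds in Theorem 2.

### 4.2 Lower bounds

We adapt the constructions of [Pr], [MRT] and [Gr], using graphs of polynomials in place of grids.

Take $m$ generic points $(x_i,y_i)$ and a $d$-dimensional space of functions in which every nonzero function has at most $d-1$ zeros. The hyperplanes $\{f:f(x_i)=y_i\}$ are in general position, so they cut the space into $\sum_{i\le d}\binom mi\ge\binom md$ regions. Choose one function from each region. Their graphs pairwise meet at most $d-1$ times, and different graphs have different sets of points below them.

We also use that $S_{g,n}$ is obtained from $S_{h,\,n+2(g-h)}$ by gluing ends in pairs. Distinct essential curves remain distinct and essential under this gluing.

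**Even $k$.** Use trigonometric polynomials of degree at most $k/2$, on a cylinder punctured at $m=|\chi|$ generic points. Here $d=k+1$. The graphs are pairwise non-homotopic, and at most two are inessential. Hence
$$N_k(S_{g,n})\ge\binom{|\chi|}{k+1}-2.\tag{6}$$

**Odd $k$.** Let $0\le h\le g$ and $m=|\chi|-2h\ge0$. Use polynomials of degree at most $k-1$ over the middle third of a tall rectangle, with $m$ generic punctures in that third. Attach $2h+1$ bands, preserving orientability, that join the left side to the right side in opposite top-to-bottom orders. The bands are pairwise interlaced, so the result has genus $h$ and two boundary components.

For each graph and each band, form a curve by joining the ends of the graph to the ends of the band with straight segments, and closing up through the band. Two such curves cross at most $k$ times:

- If they use different bands, they cross an odd number of times and at most $(k-1)+2$ times. Since $k$ is odd, they cross at most $k$ times.
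- If they use the same band, we can order them in the band so that their left segments are disjoint. They then cross at most $(k-1)+1$ times.

The homology classes of these curves in the punctured surface are distinct, even up to sign. At most two of the curves are inessential. Hence
$$N_k(S_{g,n})\ge(2h+1)\binom{|\chi|-2h}k-2.\tag{7}$$

For large $|\chi|$, the orders of magnitude in Theorem 2 follow from (6), and from (7) with $h=\lfloor g/2\rfloor$. For bounded $|\chi|$, they follow from $N_k\ge1$. The asymptotic formulas follow from (6), and from (7) with $h=g$ when $n\ge2$. When $n<2$, the error terms dominate the main terms. ∎

## 5. Proof of Theorem 3

Put $\xi=3g-3+n$ and fix a complete hyperbolic metric of finite area on $S$. All constants in this section depend only on $S$.

**Lower bound.** For large $R$, there are at least $cR^{2\xi}$ simple closed geodesics of length at most $R$ [Mi]. Simple closed geodesics lie in a fixed compact set, so any two of these intersect $O(R^2)$ times. Taking $R$ to be a small multiple of $\sqrt k$ gives $N_k(S)\ge c'k^\xi$.

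**Upper bound.** Let $\Gamma$ be a $k$-system of essential curves. If some essential curve can be made disjoint from all its members, cut along that curve and use induction on $\xi$. We may therefore assume that $\Gamma$ fills $S$.

*Step 1: after a homeomorphism, every member of $\Gamma$ has length $O(k)$.*

Ascending chains of essential subsurfaces have bounded length, so some subfamily of $\Gamma$ of bounded size fills $S$. Its union is a graph $Y$ whose complementary regions are discs and once-punctured discs. Each member of $\Gamma$ can be drawn to cross $Y$ only $O(k)$ times.

Repeatedly delete an edge that separates an unpunctured region from a different region. Then prune leaves and suppress vertices of degree two. The complement now consists of one disc if $n=0$, and of $n$ once-punctured discs otherwise. The graph has minimum degree at least three and bounded Euler characteristic. So there are finitely many possibilities for it up to homeomorphisms of $S$, and we may assume that it belongs to a fixed finite list.

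The graph cuts each member of $\Gamma$ into $O(k)$ simple arcs, drawn from a fixed finite set of homotopy classes. This proves Step 1.

*Step 2: train track coordinates.*

We use the following standard facts [PH, Chapters 1–3]. There are finitely many trivalent complete train tracks that together carry all essential curves. For each such track $\tau$:

- The space $W$ of real solutions of the switch conditions has dimension $2\xi$.
- A carried curve is determined by its weight vector. This vector lies in the lattice $\Lambda$ of integer points of $W$, and its norm is comparable to the length of the curve.
- Two train paths in the universal cover meet in a connected set, if they meet at all.
- The Thurston form
$$\omega(x,y)=\tfrac12\sum_{\text{switches}}(x_Ly_R-x_Ry_L)$$
is nondegenerate on $W$. Here $L$ and $R$ are the two branches that diverge at the switch.

For carried curves we have the familiar inequality $|\omega(\alpha,\beta)|\le i(\alpha,\beta)$. Indeed, $2\omega(\alpha,\beta)$ is a signed count of the ends of overlaps between lifts of $\alpha$ and $\beta$, modulo deck transformations. The two ends of an overlap cancel unless the lifts cross.

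*Step 3: counting lattice points.*

Fix $\tau$ and a basis of $\Lambda$. Let $V$ consist of this basis and the weight vectors of the members of $\Gamma$ carried by $\tau$. Then $|\omega(x,y)|=O(k)$ for all $x,y\in V$. For two curves this follows from Step 2, and for a curve and a basis vector it follows from Step 1.

Choose $v_1,\dots,v_{2\xi}\in V$ to maximize the absolute value $\Delta\ge1$ of their determinant in the fixed basis. Then
$$\Delta^2\det\omega=\det\big(\omega(v_i,v_j)\big)=O(k^{2\xi}).$$
Since $\det\omega\ne0$, we get $\Delta=O(k^\xi)$.

By Cramer's rule and maximality, every element of $V$ is a linear combination of the $v_i$ with coefficients in $[-1,1]$. The $v_i$ generate a sublattice of index $\Delta$ in $\Lambda$, and each of its cosets contains at most $3^{2\xi}$ such combinations. Hence $|V|\le3^{2\xi}\Delta=O(k^\xi)$. Summing over the finitely many tracks proves Theorem 3. ∎

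## References

[ABG] T. Aougab, I. Biringer, J. Gaster, *Packing curves on surfaces with few intersections*, arXiv:1610.06514.

[AG1] T. Aougab, J. Gaster, *Curves on the torus intersecting at most k times*, arXiv:2008.08172.

[AG2] T. Aougab, J. Gaster, *From arcs to curves: quadratic growth of 1-systems*, arXiv:2508.05555, version of November 2026.

[Ca] J. Cassaigne, *Complexité et facteurs spéciaux*, Bull. Belg. Math. Soc. 4 (1997).

[CL] M. Cohen, M. Lustig, *Paths of geodesics and geometric intersection numbers I*, in Combinatorial Group Theory and Topology, Ann. of Math. Studies 111, 1987.

[Ep] D. B. A. Epstein, *Curves on 2-manifolds and isotopies*, Acta Math. 115 (1966).

[Gr] J. E. Greene, *On curves intersecting at most once, II*, arXiv:1811.01413.

[HMP] A. Hubard, A. de Mesmay, H. Parlier, *Crossing number inequalities for curves on surfaces*, arXiv:2504.00916.

[HS] J. Hass, P. Scott, *Intersections of curves on surfaces*, Israel J. Math. 51 (1985).

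[JMM] M. Juvan, A. Malnič, B. Mohar, *Systems of curves on surfaces*, J. Combin. Theory Ser. B 68 (1996).

[KLS] A. Kent, C. Leininger, S. Schleimer, *Trees and mapping class groups*, J. Reine Angew. Math. 637 (2009).

[Mi] M. Mirzakhani, *Growth of the number of simple closed geodesics on hyperbolic surfaces*, Ann. of Math. 168 (2008).

[MRT] J. Malestein, I. Rivin, L. Theran, *Topological designs*, Geom. Dedicata 168 (2014), arXiv:1008.3710.

[PH] R. C. Penner, J. L. Harer, *Combinatorics of Train Tracks*, Ann. of Math. Studies 125, 1992.

[Pr] P. Przytycki, *Arcs intersecting at most once*, Geom. Funct. Anal. 25 (2015), arXiv:1402.1570.
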